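\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\al}{\tilde{\alpha}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\Lam}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
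\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Theta divisors and the locus of minimal exponent two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14K12, 14J17, Secondary: 14F10, 14H42}
\keywords{Theta divisors, minimal exponents, Hodge modules, Fourier--Mukai transform.}

\begin{abstract}
Schnell and Yang conjectured that, with two classical exceptions, the points of multiplicity at least $m$ on an irreducible theta divisor $\Theta$ in an abelian $g$-fold $A$ form a set of dimension at most $g-2m$. We go one step past this bound. If $\dim\Sing\Theta\leq g-5$, we show that the dimension is at most $\max(0,g-2m-1)$, provided that $A$ is Hodge general, or that $A$ is simple and $g\geq 4m-1$.

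This follows from a study of the locus where the minimal exponent of $\Theta$ is at most $2$. For Hodge general $A$, we prove that this locus is either finite or of codimension at most $4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\Theta)$ be an indecomposable principally polarized complex abelian variety of dimension $g$, with $\Theta$ symmetric. Write $\Sing_m(\Theta)=\{x\mid \mult_x\Theta\geq m\}$, and let $\al_x(\Theta)$ be the minimal exponent of $\Theta$ at $x$. This paper is about the closed subset
\[
Z=\{x\in\Theta\mid \al_x(\Theta)\leq 2\}.
\]
By \cite[Corollary 1.4]{SY}, it contains every component of $\Sing_m(\Theta)$, $m\geq2$, of dimension at least $g-2m$. Earlier work deals with exponents strictly below $2$, where a vanishing theorem is available. At the value $2$ that theorem fails. Our main observation is that the cohomology class responsible for the failure controls the singularities of $\Theta$ along $Z$.

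\subsection{Multiplicities of theta divisors}
Ein and Lazarsfeld \cite{EL} showed that $\Theta$ is normal with rational singularities, and that $\dim\Sing_m(\Theta)\leq g-m-1$. The first part of the next conjecture is due to Casalaina-Martin \cite[Question 4.7]{CM}, and the second to Schnell and Yang \cite[Conjecture 1.11]{SY}. The empty set has dimension $-\infty$.

\begin{conjecture}\label{conj}
Let $m\geq 2$.
\begin{enumerate}
\item One has $\dim\Sing_m(\Theta)\leq g-2m+1$.
\item Equality occurs only for hyperelliptic Jacobians and for intermediate Jacobians of smooth cubic threefolds.
\end{enumerate}
\end{conjecture}

Musta\c{t}\u{a} and Popa \cite{MuP} proved (1) for isolated singularities. Schnell and Yang \cite[Theorem 1.12]{SY} proved both parts when the center of minimal exponent is a curve. Recently Meng--Popa \cite{MeP} and Huang--Jiang \cite{HJ}, using a theorem of Chen \cite{Chen}, showed that $\dim\Sing\Theta=g-3$ only for hyperelliptic Jacobians. Meng and Popa also proved (1) when $m\leq3$, $g\leq6$ or $\dim\Sing\Theta\leq2$. They obtained the following statement under the generic vanishing conjecture of \cite{PP}. We need it as a first step, and give a short unconditional proof based on their work.

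\begin{thm}\label{thm:below}
If $(A,\Theta)$ is not a hyperelliptic Jacobian, then $\al_x(\Theta)<2$ for at most one point $x$. Part (1) of Conjecture \ref{conj} holds, and so does part (2) when $g\neq 2m-1$.
\end{thm}

\subsection{Beyond the conjectured bound}
Call $A$ \emph{Hodge general} if its Mumford--Tate group is $\mathrm{GSp}_{2g}$. Such an $A$ is simple. Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $A$ is simple and $\dim\Sing\Theta\leq g-5$. Then $\dim Z<(g-1)/2$. If moreover $A$ is Hodge general, then $Z$ is finite.
\end{thm}

\begin{corollary}\label{cor:main}
Suppose that $\dim\Sing\Theta\leq g-5$, and let $m\geq2$. If $A$ is Hodge general, or if $A$ is simple and $g\geq 4m-1$, then
\[
\dim\Sing_m(\Theta)\leq\max(0,\,g-2m-1).
\]
\end{corollary}

The hypothesis on $\Sing\Theta$ is necessary in the theorem, because a component of $\Sing\Theta$ of codimension at most $4$ in $A$ lies in $Z$. Thus, for Hodge general $A$ and $g\geq5$, the set $Z$ is infinite exactly when $(A,\Theta)$ belongs to the Andreotti--Mayer locus $\{\dim\Sing\Theta\geq g-4\}$. This locus contains the Jacobians and the other families studied in \cite{Deb88}. Conjecture \ref{conj} is modelled on Martens' theorem for curves, and Corollary \ref{cor:main} corresponds to Mumford's refinement of that theorem \cite{Mum}.

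Two cases are not settled here: part (2) of the conjecture for $g=2m-1$, and the finiteness of $Z$ when $A$ is simple but not Hodge general (see \S\ref{sec:question}).

\subsection{Global properties}
Put $L=\cO_A(\Theta)$ and $\theta=c_1(L)$. Hodge theory gives $Z$ a scheme structure, recalled in \S\ref{sec:hodge}. We write $d=\dim Z$ and $c=g-d$.

\begin{thm}\label{thm:global}
Suppose that $A$ is simple, $\dim\Sing\Theta\leq g-4$ and $d\geq1$. Then $Z$ is reduced and Gorenstein of pure dimension $d$, one has $\omega_Z\cong (L^2\otimes P)|_Z$ for some $P\in\Pic^0(A)$ with $P^2\cong\cO_A$, and
\begin{equation}\label{eq:ch}
\ch(\cO_Z\otimes L)=2\sum_{k\geq0}\frac{\theta^{c+2k}}{(c+2k)!}.
\end{equation}
\end{thm}

The proof starts from the idea in \cite{MeP,HJ} of exploiting the symmetry of the Pontryagin square of $L$. We adapt it to allow finitely many twists with nonzero cohomology, and then follow the approach to theta-duality of Pareschi and Popa \cite{PP}.

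\subsection{Local properties}
\begin{thm}\label{thm:local}
In the situation of Theorem \ref{thm:global}, suppose that $A$ is Hodge general or that $d\geq(g-1)/2$. Then $c=2\mu$ is even, and $\Theta$ has multiplicity $\mu$ along every component of $Z$. The singularity of $\Theta$ on a general slice transverse to $Z$ is analytically the cone over a hypersurface of degree $\mu$ in $\PP^{2\mu-1}$ with minimal exponent greater than $2$.
\end{thm}

To prove this, we use the hard Lefschetz theorem to turn a cohomology class of $\cI_Z\otimes L^2\otimes P$ into a polyvector field tangent to $\Theta$, which induces an Euler vector field on each slice. This is analogous to the relation between defects and Jacobian syzygies for projective hypersurfaces \cite{Dim}.

When $\mu\geq3$, the hypersurfaces in Theorem \ref{thm:local} are GIT stable, and this makes the normal bundle of $Z$ projectively flat. For $d\geq2$ that contradicts \eqref{eq:ch}. For $d=1$ we use Castelnuovo's method, as in \cite{SY}.

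\section{Fourier--Mukai transforms and Hodge modules}

We write $V=T_0A$, and $\partial_v$ for the invariant vector field defined by $v\in V$. Let $\vartheta$ be the section of $L$ defining $\Theta$, and put $p_\pm(x,y)=x\pm y$. Subvarieties are integral.

\subsection{Nondegenerate subvarieties}\label{sec:nondeg}
An $e$-dimensional subvariety $X\subseteq A$ is \emph{geometrically nondegenerate} if no nonzero decomposable form in $\Lam^eV^*$ vanishes on $X$. Equivalently, any given subspace of $V$ of dimension $g-e$ is complementary to $T_xX$ for general $x$. In that case $\dim(X+Y)=\min(g,e+\dim Y)$ for every subvariety $Y$, so the theta-dual
\[
X^\vee=\{a\in A\mid X+a\subseteq\Theta\}
\]
has codimension at least $e+1$. If $A$ is simple, all subvarieties are geometrically nondegenerate. See \cite{Ran} and \cite[Chapter VIII]{Deb99}.

\subsection{The Fourier--Mukai transform}
Put $P_a=t_a^*L\otimes L^{-1}$ and $\vartheta_a=t_a^*\vartheta$, where $t_a(x)=x+a$. Let $\Phi$ be the Fourier--Mukai transform, so that the derived fiber of $\Phi(E)$ at $a$ is $\mathbf{R}\Gamma(E\otimes P_a)$. Write $E*E'=\mathbf{R}p_{+*}(E\boxtimes E')$. By \cite{Muk}, $\Phi$ is an equivalence, and
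\begin{gather*}
\Phi^2=(-1)^*[-g],\qquad \Phi(L)=L^{-1},\qquad \Phi(\C_a)=P_a,\\
\Phi(E\otimes P_a)=t_a^*\Phi(E),\qquad \Phi(E*E')=\Phi(E)\otimes^{\mathbf L}\Phi(E').
\end{gather*}
On Chern characters it induces isomorphisms $H^{2g-2j}(A)\to H^{2j}(A)$, which send $\theta^{g-j}/(g-j)!$ to $(-\theta)^j/j!$.

The involution $\sigma_a(x)=a-x$ acts on $L\otimes\sigma_a^*L\cong L^2\otimes P_{-a}$. Every global section is invariant, because second order theta functions are even. Equivalently, exchanging the two factors induces the identity of the vector bundle $L*L$.

\subsection{The ideal of $Z$}\label{sec:hodge}
Consider $\cO_A(*\Theta)$ as a mixed Hodge module \cite{Sai88,Sai90}, and let $\cM=W_{g+1}\cO_A(*\Theta)$. The quotient $\cM/\cO_A$ underlies the intersection complex of $\Theta$. Since $\Theta$ has rational singularities, the Hodge filtrations begin with
\[
F_0\cM=F_0\cO_A(*\Theta)=L,\qquad F_1\cM=\cI_Z\otimes L^2,\qquad F_1\cO_A(*\Theta)=I_1(\Theta)\otimes L^2.
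\]
The Hodge ideal $I_1(\Theta)$ has zero set $\{\al_x<2\}$, and the weighted Hodge ideal $\cI_Z$ has zero set $\{\al_x\leq 2\}$; see \cite{Sai16,Ola}. We use $\cI_Z$ to make $Z$ a scheme. It is invariant under $-1$.

Let $\cK_k(\cM)$ be the $k$-th graded piece of the de Rham complex, with $\Lam^iV\otimes\gr^F_{k-i}\cM$ in degree $-i$. If $\LL$ is the unitary local system of $P\in\Pic^0(A)$, Saito's theory (see \cite{SS} for complex coefficients) gives
\begin{equation}\label{eq:IH}
\HH^j\bigl(A,\cK_k(\cM/\cO_A)\otimes P\bigr)=\IH^{g-1-k,\,j+k}(\Theta,\LL).
\end{equation}
On the left, $H^{1,0}(A)=V^*$ acts by contraction and $H^{0,1}(A)$ by cup product. The connecting maps for $0\to\cO_A\to\cM\to\cM/\cO_A\to0$ are the graded pieces of the Gysin maps $\IH^n(\Theta,\LL)\to H^{n+2}(A,\LL)$.

\begin{lemma}\label{lem:hodge}
\leavevmode
\begin{enumerate}
\item For $i\geq1$, the natural map $H^i(\cI_Z\otimes L^2\otimes P)\to\IH^{g-2,i+1}(\Theta,\LL)$ is an isomorphism onto the kernel of the Gysin map.
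\item If $A$ is simple, these groups vanish for all but finitely many $P$.
\item The scheme $Z$ is reduced at every point where $\al_x(\Theta)=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\cK_1(\cM)=[V\otimes L\to(\cI_Z\otimes L^2)/L]$, and $L\otimes P$ has no higher cohomology. So $H^i(\cI_Z\otimes L^2\otimes P)=\HH^i(\cK_1(\cM)\otimes P)$ for $i\geq1$. By hard Lefschetz on $A$, the Gysin map is surjective for $n\geq g-1$. This gives (1). Then (2) follows from \cite{KW}: a perverse sheaf on a simple abelian variety has cohomology only in degree $0$ after all but finitely many rank one twists.

For (3), work on the open set where $I_1(\Theta)$ is trivial. There $\cO_A(*\Theta)/\cM$ has $F_0=0$ and $F_1=\cO_Z\otimes L^2$. Its sections supported on $Z$ form a mixed Hodge submodule containing $F_1$. By \cite[Lemme 3.2.6]{Sai88}, a function vanishing on the set $Z$ therefore maps $F_1$ into $F_0=0$.
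\end{proof}

\subsection{Sums and differences}
Decompositions $\Theta=X+Y$ were studied by Schreieder \cite{Sch}. We need the case where the difference lies in $\Theta$ as well.

\begin{lemma}\label{lem:sum}
Let $X,Y\subseteq A$ be subvarieties of positive dimension with $\dim X+\dim Y=g-1$, and assume that $Y$ is geometrically nondegenerate. If $X+Y$ and $X-Y$ both lie in $\Theta$, then $\dim\Sing\Theta\geq g-3$.
\end{lemma}

\begin{proof}
Choose resolutions $X'$ and $Y'$. Both maps $p_\pm\colon X'\times Y'\to\Theta$ are dominant, and their differentials have the same image in $V$ at every point. So the sections $(d\vartheta)\circ p_\pm$ of $V^*\otimes p_\pm^*L$ are nonzero and generically proportional. If $J_\pm$ are the divisorial parts of their zero schemes, then
\[
[J_+]-[J_-]=p_+^*\theta-p_-^*\theta.
\]

Put $e=\dim X$ and fix a general point $x\in X$. Choose linear coordinates $z_1,\dots,z_g$ on $V$, unitary for $\theta$, such that $T_xX$ is spanned by the first $e$ basis vectors. Let $dx_j$ and $dy_j$ be the pullbacks of $dz_j$ to $X'$ and $Y'$. Let $\psi$ be the K\"unneth component of $p_+^*(dz_1\wedge\dots\wedge dz_{g-2})$ of degree $e-1$ on $X'$, and hence of top degree on $Y'$.

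Suppose that $\dim\Sing\Theta\leq g-4$. Since $p_\pm(J_\pm)\subseteq\Sing\Theta$, the differential of $p_+$ has rank at most $g-3$ along $J_+\cup J_-$. So $\psi$ vanishes there, and $(p_+^*\theta-p_-^*\theta)\cup\psi=0$. Up to a nonzero constant, this class is
\[
\sum_jdx_j\wedge d\bar y_j\wedge\psi\ \in\ H^0(X',\Omega^e)\otimes H^{\dim Y,1}(Y').
\]
Evaluating the first factor at $x$ shows that $\sum_{j\leq e}dy_j\wedge d\bar y_j\wedge\eta$ is exact on $Y'$, where $\eta=dy_{e+1}\wedge\dots\wedge dy_{g-2}$. Multiply by $\bar\eta$ and integrate. We get $dy_j\wedge\eta=0$ for $j\leq e$, which contradicts the nondegeneracy of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:below}]
Let $Z_1$ be the subscheme defined by $I_1(\Theta)$, and assume that it is nonempty. By \cite[Theorem 28.2]{MuP}, no twist of $I_1(\Theta)\otimes L^2$ by $\Pic^0(A)$ has higher cohomology. By \cite{MeP,HJ}, it follows that $Z_1$ is integral and geometrically nondegenerate, and that $X+Z_1=\Theta$ for a subvariety $X$ of dimension $g-1-\dim Z_1$. Moreover $Z_1=-Z_1$. If $\dim Z_1\geq1$, Lemma \ref{lem:sum} gives $\dim\Sing\Theta=g-3$, so $(A,\Theta)$ is a hyperelliptic Jacobian by \cite{MeP,HJ}. These satisfy the conjecture by Martens' theorem.

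Otherwise $Z_1$ is a reduced point. If $W$ is a component of $\Sing_m(\Theta)$ of codimension $r\leq2m-1$, then $I_1(\Theta)$ vanishes along $W$ to order at least $\min(m-1,2m-r)$, by \cite[Theorem E]{MuP}. So $W=Z_1$ and this minimum is $1$. Since $r=g\geq3$ by normality of $\Theta$, we get $g=2m-1$.
\end{proof}

\section{Global properties}

\begin{setup}\label{setup}
From now on $A$ is simple, $\dim\Sing\Theta\leq g-4$, and $d=\dim Z\geq1$. We put $\cF=\cI_Z\otimes L$, and write $L_C=L\otimes\cO_C$ for a closed subscheme $C$.
\end{setup}

\subsection{A vanishing lemma}
For a closed subscheme $C\subseteq Z$, there are two morphisms $L_Z*L\to L_Z*L_C$. One restricts the second factor to $C$. The other exchanges the factors and then restricts both. Let $\psi_C$ be their difference. After twisting by $P_a$, it acts on cohomology by
\begin{equation}\label{eq:psi}
u\otimes\vartheta_a\longmapsto u\otimes\vartheta_a|_C-\vartheta_a|_Z\otimes u|_C,\qquad u\in H^j(L_Z\otimes P_a).
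\end{equation}
The composition of $\psi_C$ with $L*L\to L_Z*L$ is zero, so $\psi_C$ factors through $(\cF*L)[1]$. Its target has no cohomology in negative degrees, so it even factors through
\[
\cT=\tau_{\geq0}\bigl((\cF*L)[1]\bigr).
\]
By Lemma \ref{lem:hodge}(2) and base change, the cohomology sheaves of $\cT$ have finite length.

\begin{lemma}\label{lem:van}
Let $n\geq1$. Suppose that $\cO_{Z\times C}$ has depth at least $n$ at every scheme point lying in a closed fiber of $p_+$. If $\vartheta_a|_C\neq0$, then $H^i(\cF\otimes P_a)=0$ for $i\leq n$.
\end{lemma}

\begin{proof}
The local cohomology of $L_Z*L_C$ at a closed point is that of $L_Z\boxtimes L_C$ along the corresponding fiber. It therefore vanishes in degrees below $n$. Hence $\psi_C$ factors through $\tau_{\geq n}\cT$, and \eqref{eq:psi} is zero for $j<n$. This forces $H^j(L_Z\otimes P_a)=0$ for $0<j<n$, and $H^0(L_Z\otimes P_a)=\C\vartheta_a$. The claim follows from the ideal sequence of $Z$.
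\end{proof}

\subsection{The Cohen--Macaulay property}
Since $H^i(\cF\otimes P_a)=0$ for $i>d+1$, the complex $\Phi(\cF)$ is locally a complex of vector bundles in degrees $0,\dots,d+1$.

\begin{prop}\label{prop:CM}
The scheme $Z$ is reduced and Cohen--Macaulay of pure dimension $d$.
\end{prop}

\begin{proof}
Let $\delta$ be the least depth of $\cO_Z$ at a closed point, and suppose that $\delta<d$. The points of depth $\delta$ form a closed set $\Sigma$ of dimension at most $\delta$. Let $W$ be a $d$-dimensional component of $Z$, and let $a\notin W^\vee$. The $(g+1)$-tuples of points lying in a common translate of $-\Sigma$ depend on at most $g+(g+1)(d-1)<(g+1)d$ parameters. So an integral curve $C\subseteq W$ through $g+1$ general points lies in no translate of $-\Sigma$, and $\vartheta_a|_C\neq0$.

At a closed point, $Z\times C$ has depth at least $\delta+1$. A curve in a fiber of $p_+$ contains a closed point $(x,y)$ with $x\notin\Sigma$, where the depth is at least $\delta+2$. So the depth at the generic point of that curve is at least $\delta+1$. By Lemma \ref{lem:van}, $\Phi(\cF)$ is concentrated in degrees $\geq\delta+2$ outside $W^\vee$.

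Now $\codim W^\vee\geq d+1\geq\delta+2$, so the local cohomology of $\Phi(\cF)$ along $W^\vee$ vanishes in degrees $\leq\delta+1$ as well. Thus $\HH^j(\Phi(\cF)\otimes P)=0$ for all $j\leq\delta+1$ and all $P\in\Pic^0(A)$. By Mukai's inversion formula, $\cI_Z$ has projective dimension at most $g-\delta-2$. Then $\cO_Z$ has depth at least $\delta+1$ at every closed point, a contradiction.

So $Z$ is Cohen--Macaulay of pure dimension $d$. It is generically reduced by Theorem \ref{thm:below} and Lemma \ref{lem:hodge}(3), and hence reduced.
\end{proof}

\subsection{The transform of the ideal sheaf}
The next statement contains Theorem \ref{thm:global}.

\begin{prop}\label{prop:FM}
Formula \eqref{eq:ch} holds, and $h^0(L_Z\otimes P_a)=1$ for $a\notin Z^\vee$. There is a point $b\in A$ with $2b=0$ such that $\sigma=\sigma_b$ and $\cL=L\otimes\sigma^*L$ have the following properties.
\begin{enumerate}
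\item One has $\sigma(Z)=Z$ and $\omega_Z\cong\cL|_Z$.
\item For $a\neq b$ and $i\geq1$, one has $H^i(\cI_Z\otimes L\otimes\sigma_a^*L)=0$.
\item One has $h^1(\cI_Z\otimes\cL)=\binom gd$ and $h^{d+1}(\cI_Z\otimes\cL)=1$. The cup product
\[
H^0(\cI_Z\otimes\cL)\otimes H^{d+1}(\cO_A)\to H^{d+1}(\cI_Z\otimes\cL)
\]
is nonzero.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: computing $\Phi(\cF)$.} Since $Z=-Z$, Lemma \ref{lem:sum} shows that $\codim Z^\vee\geq d+2$. Put $U=A\setminus Z^\vee$. The fibers of $p_+$ have codimension at least $d$ in the Cohen--Macaulay scheme $Z\times Z$, so Lemma \ref{lem:van} applies with $C=Z$ and $n=d$. Hence, for $a\in U$, the sheaf $\cF\otimes P_a$ has cohomology only in degree $d+1$, and $h^0(L_Z\otimes P_a)=1$. By the acyclicity lemma,
\[
\Phi(\cF)=\cG[-d-1],
\]
where $\cG$ is a sheaf of projective dimension at most $d+1$ that is locally free on $U$. Its associated points have codimension at most $d+1$, so it is torsion-free.

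On $U$, the cohomology sheaves of $\Phi(L_Z)$ are $L^{-1}$ in degree $0$ and $\cG$ in degree $d$. By \eqref{eq:psi}, the morphism $\cH^d\Phi(\psi_Z)$ is a split injection $\cG\otimes L^{-1}\to(\cG\otimes L^{-1})^{\oplus2}$ on $U$. It factors through the vector bundle $\Phi(\cH^d\cT)$. So $\cG\otimes L^{-1}$ is a direct summand of this bundle on $U$, and the idempotent extends to $A$. Since $\Phi$ is an equivalence, $\cG^{**}\otimes L^{-1}$ is the transform of a sheaf of some finite length $r$. In particular, $\ch(\cG)=re^\theta$ in degrees $\leq d+1$.

On the other hand,
\begin{equation}\label{eq:compare}
(-1)^{d+1}\ch(\cG)=e^{-\theta}-\ch\Phi(L_Z),
\end{equation}
and $\ch_j\Phi(L_Z)=0$ for $j>d$. In degree $d+1$ this gives $r=1$. Therefore
\begin{equation}\label{eq:G}
\Phi(\cI_Z\otimes L)=\cI_Y\otimes L\otimes P_b\,[-d-1]
\end{equation}
for a point $b$ and a subscheme $Y$ supported in $Z^\vee$. In degree $d+2$, \eqref{eq:compare} shows that $Y$ is nonempty. By the bound on projective dimension, $Y$ is Cohen--Macaulay of dimension $c-2$. In degrees $j\leq d$, \eqref{eq:compare} gives $\ch_j\Phi(L_Z)=(1+(-1)^{d-j})(-\theta)^j/j!$, which is \eqref{eq:ch}.

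\emph{Step 2: proof of (1).} Dualizing the triangle $\Phi(\cF)\to L^{-1}\to\Phi(L_Z)$ gives an exact sequence
\[
\cH^0\bigl(\Phi(L_Z)^*\bigr)\to L\to\omega_Y\otimes L^{-1}\otimes P_{-b}\to0.
\]
Hence $\omega_Y\cong (L^2\otimes P_b)|_Y$. For $z\in Z$, the morphism $\vartheta_z\colon L^{-1}\to P_z$ is the transform of $L\to L|_z$, so it factors through $\Phi(L_Z)$. The sequence then shows that $\vartheta_z$ vanishes on the scheme $Y$. Applying $\Phi$ to \eqref{eq:G} gives
\[
\Phi(\cI_Y\otimes L)=\cI_{b-Z}\otimes L\otimes P_{-b}\,[1-c].
\]
The derived fiber of the left side at $z$ has nonzero cohomology in degree $0$, so $z\in b-Z$. Thus $Z=b-Z$. Dualizing as before, with the roles of $Y$ and $Z$ exchanged, gives $\omega_Z\cong\cL|_Z$.

\emph{Step 3: proof of (2) and (3).} Since $\Phi(L^{-1}\otimes P_a)=L\otimes P_a[-g]$, we get from \eqref{eq:G} that
\[
H^i(\cI_Z\otimes L^2\otimes P_{-a})=\mathrm{Ext}^i(L^{-1}\otimes P_a,\cF)\cong H^{c-1+i}(\cI_Y\otimes P_{b-a}).
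\]
As $\dim Y=c-2$, the last group maps onto $H^{c-1+i}(P_{b-a})$ for $i\geq0$, and bijectively for $i\geq1$. The isomorphism respects Yoneda products, so it is $H^*(\cO_A)$-linear up to an automorphism of this graded algebra. This proves (2) and (3). They characterize $b$, so $Z=-Z$ implies $b=-b$.
\end{proof}

\begin{corollary}\label{cor:lci}
If $\dim\Sing\Theta\leq g-5$, then $Z$ has only hypersurface singularities outside a closed subset of dimension at most $d-3$.
\end{corollary}

\begin{proof}
Let $Y_0$ be a component of $Y_{\mathrm{red}}$. For $z\in Z$ and $y\in Y_0$, the covector $d\vartheta(z+y)$ annihilates $T_zZ+T_yY_0$. If $\dim T_zZ\geq d+2$, this sum is $V$ for general $y$, so $z+Y_0\subseteq\Sing\Theta$. By \S\ref{sec:nondeg}, the set of such $z$ has dimension at most $(g-5)-(c-2)=d-3$.
\end{proof}

\section{Local properties}

\subsection{Derivatives of second order theta functions}
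Restricting $d$-forms to $Z$ defines an element $\tau\in\Lam^dV\otimes H^0(Z,\cL)$, by the rule $\langle\tau,\eta\rangle=\eta|_Z\in H^0(\omega_Z)$. At a smooth point $z$, the value $\tau_z$ spans $\Lam^dT_zZ$. Contraction with $c_1(\cL)$ gives an isomorphism $V\cong H^1(\cO_A)$, which extends to $\kappa\colon\Lam^\bullet V\cong H^\bullet(\cO_A)$.

\begin{lemma}\label{lem:der}
The $\sigma$-anti-invariant part of $H^0(Z,\cL)$ has dimension $\binom gd$. There is a generator $e$ of $H^{d+1}(\cI_Z\otimes\cL)$ with the following property. For $s\in H^0(\cI_Z\otimes\cL)$, define $\omega_s\in\Lam^{d+1}V^*$ by $s\cup\kappa(w)=\langle w,\omega_s\rangle e$. Then
\[
\partial_vs|_Z=\langle v\wedge\tau,\omega_s\rangle\qquad\text{for all }v\in V.
\]
\end{lemma}

\begin{proof}
Let $\delta\colon H^j(Z,\cL)\to H^{j+1}(\cI_Z\otimes\cL)$ be the connecting map. It is bijective for $j=d$. For $j=0$ it is injective on anti-invariant sections, because all sections on $A$ are invariant.

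The trace of $\eta|_Z\cup\kappa(w)\in H^d(\omega_Z)$ is $\int_Z\eta\wedge\kappa(w)$, up to a constant, and $[Z]$ is a multiple of $\theta^c$. So for a suitable generator $e$,
\begin{equation}\label{eq:pair}
\delta(\eta|_Z)\cup\kappa(w)=\langle w,\eta\rangle e,\qquad \eta\in\Lam^dV^*,\ w\in\Lam^dV.
\end{equation}
By dimension, $\eta\mapsto\delta(\eta|_Z)$ is an isomorphism onto $H^1(\cI_Z\otimes\cL)$. Since $h^0(\cO_Z)=h^d(\omega_Z)=1$, the isomorphism $\omega_Z\cong\cL|_Z$ is equivariant up to a sign. Hence all the $\eta|_Z$ lie in one eigenspace of $\sigma$.

The section $\partial_vs|_Z$ is anti-invariant. Differentiating transition functions gives $\delta(\partial_vs|_Z)=s\cup\kappa(v)$, for the appropriate normalization of $c_1$. By Proposition \ref{prop:FM}(3), this is nonzero for some $s$ and $v$. So the eigenvalue above is $-1$, and the anti-invariant sections are exactly the $\eta|_Z$. Writing $\partial_vs|_Z=\eta|_Z$, we read off from \eqref{eq:pair} that $\langle w,\eta\rangle=\langle v\wedge w,\omega_s\rangle$.
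\end{proof}

\subsection{A polyvector field tangent to $\Theta$}
Write $\cL=L^2\otimes P$. The local system $\LL$ of $P$ has monodromy in $\{\pm1\}$, so it is defined over $\Q$. In local formulas we use a flat frame of $P$ and a local trivialization of $L$. For a polyvector field $B$, put $\dv B=\sum_k\iota_{dz_k}\partial_kB$ in linear coordinates.

Define a rational Hodge substructure $K^n\subseteq\IH^n(\Theta,\LL)$ as follows. If $P$ is nontrivial, it is the whole space. If $P$ is trivial, it is the subspace on which $(-1)^*$ acts as $(-1)^{n+1}$. In both cases $K^\bullet$ is an $H^\bullet(A)$-submodule that satisfies the hard Lefschetz theorem and is killed by the Gysin map.

Every $s\in H^0(\cI_Z\otimes\cL)$ defines a class in $K^{g-2,1}$. Indeed, when $P$ is trivial, this class comes from the form $s\vartheta^{-2}dz_1\wedge\dots\wedge dz_g$, and $s\vartheta^{-2}$ is even. So Proposition \ref{prop:FM}(3) and Lemma \ref{lem:hodge}(1) give $K^{g-2,d+2}=\C e$. By hard Lefschetz,
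\[
K^{c-3,1}=\C\beta,\qquad\text{where }\theta^{d+1}\cup\beta=e.
\]
Define $\varphi\in\End(\Lam^{d+1}V)$ by
\begin{equation}\label{eq:phi}
\eta\cup\beta\cup\kappa(w)=\langle\varphi(w),\eta\rangle\, e,\qquad\eta\in\Lam^{d+1}V^*,\ w\in\Lam^{d+1}V.
\end{equation}
It is nonzero, because $\theta^{d+1}\cup\beta\neq0$.

\begin{prop}\label{prop:B}
There is an element $B\in\Lam^{d+1}V\otimes H^0(\cI_Z\otimes\cL)$ such that the local $d$-vector field $t=\vartheta^{-1}\iota_{d\vartheta}B$ is holomorphic, and
\[
2t|_Z=(\dv B)|_Z,\qquad \partial_vB|_Z=\varphi(v\wedge\tau)\quad\text{for all }v\in V.
\]
\end{prop}

\begin{proof}
The Gysin map kills $\beta$. So by \eqref{eq:IH}, $\beta$ lifts to $\HH^{-d-1}(\cK_{d+2}(\cM)\otimes P)$. The complex $\cK_{d+2}(\cM)$ begins in degree $-d-2$ with
\[
\Lam^{d+2}V\otimes L\to\Lam^{d+1}V\otimes\gr^F_1\cM\to\Lam^dV\otimes\gr_2^F\cM.
\]
As $H^1(L\otimes P)=0$, the lift is represented by a global section $B$ of $\Lam^{d+1}V\otimes F_1\cM\otimes P$. The cocycle condition says that
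\[
\dv(\vartheta^{-2}B)=\vartheta^{-2}(\dv B-2t)
\]
has coefficients in $F_1\cM=\vartheta^{-2}\cI_Z$. This gives the assertions about $t$. After adjusting the sign of $B$, the section $s=\langle B,\eta\rangle$ has class $\eta\cup\beta$ for every $\eta\in\Lam^{d+1}V^*$. Thus $\langle w,\omega_s\rangle=\langle\varphi(w),\eta\rangle$, and Lemma \ref{lem:der} gives the last formula.
\end{proof}

\begin{lemma}\label{lem:scalar}
If $A$ is Hodge general, or if $d\geq(g-1)/2$, then $\varphi$ is a scalar.
\end{lemma}

\begin{proof}
Suppose first that $A$ is Hodge general. The Mumford--Tate group $G$ of $H^1(A)\oplus K^{c-2}\oplus\Q(1)$ maps onto $\mathrm{GSp}_{2g}$. Cup product followed by the inverse of $\theta^{d+1}$ is a morphism of Hodge structures
\[
H^{2d+2}(A)(d+1)\otimes K^{c-2}\to K^{c-2},
\]
so it is $G$-equivariant. The centralizer of the Deligne torus in $G_\C$ preserves the line $K^{c-3,1}$, and hence commutes with $\varphi$. It maps onto the corresponding centralizer in $\mathrm{GSp}_{2g}(\C)$, so it acts on $V$ through all of $\mathrm{GL}(V)$. Now apply Schur's lemma.

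For the second case, consider the partial trace $\varphi_0=\sum_k\iota_{dz_k}\varphi(\partial_k\wedge-)\in\End(\Lam^dV)$. By Proposition \ref{prop:B}, $\varphi_0(\tau)=2t|_Z$. Since $\iota_{d\vartheta}t=0$, contracting $t$ with any $(d-1)$-form gives a vector field that annihilates $\vartheta$. Its flow preserves $\Theta$, and hence $Z$. So $t_z\in\Lam^dT_zZ$ at each smooth point $z$. Thus $\tau_z$ is an eigenvector of $\varphi_0$, and the eigenvalue is constant on each component of $Z$.

Give $V$ the hermitian metric defined by $\theta$. Since $[Z]$ is a multiple of $\theta^c$, the integral over $Z$ of the orthogonal projection onto $\C\tau_z$ is a positive multiple of the identity of $\Lam^dV$. Split this integral according to the eigenvalue. The identity becomes a sum of hermitian operators with images in distinct eigenspaces of $\varphi_0$. So these eigenspaces span $\Lam^dV$ and are mutually orthogonal. If two eigenvalues occurred, the decomposable form dual to some $\tau_z$ would vanish on a component of $Z$, contrary to \S\ref{sec:nondeg}. Hence $\varphi_0$ is a scalar.

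Up to a constant, the partial trace is the dual Lefschetz operator $H^{d+1,d+1}(A)\to H^{d,d}(A)$. It maps scalars onto scalars, and it is injective when $2d+2>g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
Let $T$ be the intersection of $d$ general very ample divisors. It meets each component of $Z$ transversally, at points where $\Theta$ has its generic multiplicity along that component. By the restriction theorem \cite[Theorem 1.2 and Lemma 3.10]{SY}, the divisor $\Theta|_T$ has minimal exponent greater than $2$ outside $Z\cap T$.

Let $z\in Z\cap T$. Choose local equations $x_1,\dots,x_d$ for $T$, and put $dx=dx_1\wedge\dots\wedge dx_d$. The formula $\xi(h)=\langle B,dh\wedge dx\rangle$ defines a vector field tangent to $T$ and vanishing at $z$. It satisfies $\xi(\vartheta)=\langle t,dx\rangle\vartheta$.

By Lemma \ref{lem:scalar}, $\varphi=\lambda\cdot\mathrm{id}$ with $\lambda\neq0$. Proposition \ref{prop:B} shows that the linear part of $\xi|_T$ at $z$ is $\lambda\langle\tau_z,dx\rangle\cdot\mathrm{id}$, and that $2t_z=c\lambda\tau_z$. After rescaling $\xi$, its linear part is the identity and
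\[
\xi(\vartheta)=h\vartheta\qquad\text{with } h(z)=c/2.
\]
By Poincar\'e's linearization theorem, $\xi|_T$ is the Euler vector field in suitable analytic coordinates. Let $h=\sum_kh_k$ be the homogeneous expansion, and put $u=\exp(\sum_{k\geq1}h_k/k)$. Then $\xi(\vartheta/u)=(c/2)\,\vartheta/u$ on $T$. So $\vartheta/u$ is a homogeneous polynomial of degree $\mu=c/2$. The punctured cone has minimal exponent greater than $2$, and so does the projective hypersurface. \qed

\section{Application: the dimension of the multiplicity loci}

We now prove Theorem \ref{thm:main} by contradiction. Suppose that $A$ is simple, that $\dim\Sing\Theta\leq g-5$ and $d\geq1$, and that $A$ is Hodge general or $d\geq(g-1)/2$. Theorem \ref{thm:local} applies, and $c\geq5$ gives $\mu\geq3$.

\subsection{The normal bundle}\label{sec:normal}
The next lemma is a special case of a theorem of Park \cite{Park}. We include a proof.

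\begin{lemma}\label{lem:GIT}
Let $f$ be a form of degree $\mu\geq3$ in $c=2\mu$ variables. If the projective hypersurface $X=\{f=0\}$ has minimal exponent greater than $2$, then $f$ is GIT stable.
\end{lemma}

\begin{proof}
Suppose not. By the Hilbert--Mumford criterion, there are coordinates and weights $0=w_1\leq\dots\leq w_c$ with $\sum w_i\leq2$, such that every monomial of $f$ has weight at least $1$. The linear space $\Lambda$ where the variables of positive weight vanish lies in $X$. At a singular point of $X$ on $\Lambda$, the minimal exponent would be at most $\sum w_i\leq2$, by the weighted bound of \cite[Proposition 2.1]{CDM}. So $X$ is smooth along $\Lambda$.

The derivative $\partial_if$ vanishes on $\Lambda$ unless $w_i\geq1$. Suppose that $w_2=0$. Either at most one weight is $\geq1$ and $\dim\Lambda\geq1$, or exactly two are and $\dim\Lambda=c-3\geq2$. In both cases the derivatives have a common zero on $\Lambda$, a contradiction.

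Suppose that $w_2>0$. Smoothness along $\Lambda$ gives $w_c\geq1$. Then $(c-2)w_2\leq1$, so $\varepsilon=1-\mu w_2>0$. The weights $\varepsilon^{-1}(0,0,w_3-w_2,\dots,w_{c-1}-w_2,\varepsilon)$ satisfy the same two conditions, and we are in the previous case.
\end{proof}

Let $Z^\circ\subseteq Z$ be the open set where $Z$ has at most hypersurface singularities, and let $N$ be its normal bundle. The sheaf $\cO_A/\cI_Z^\mu$ has no embedded points on $Z^\circ$. So $\vartheta$ lies in $\cI_Z^\mu$ there, and it defines a section
\[
f\in H^0(Z^\circ,\mathrm{Sym}^\mu N^*\otimes L).
\]
By Theorem \ref{thm:local} and Lemma \ref{lem:GIT}, the form $f_z$ is stable for $z$ in a dense open subset.

If $d\leq2$, put $S=Z$. Otherwise let $S$ be the surface cut out on $Z$ by $d-2$ general members of $|3L|$. By Corollary \ref{cor:lci}, $S\subseteq Z^\circ$. Put $\gamma=\theta-\frac12c_1(N)$ on $S$. We have
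\[
e^\theta\,\mathrm{td}(N)^{-1}=1+\gamma+\bigl(\tfrac12\gamma^2+\tfrac1{12}\ch_2(N)\bigr)+\cdots.
\]
Apply Grothendieck--Riemann--Roch to the regular embedding of $S$ into the intersection of the chosen divisors (into $A$, if $d\leq2$), and compare with \eqref{eq:ch}. This gives $\int_S\gamma\,\theta^{\dim S-1}=0$. If $d\geq2$, it also gives
\begin{equation}\label{eq:RR}
\int_S\bigl(\tfrac12\gamma^2+\tfrac1{12}\ch_2(N)\bigr)=\frac1{(c+1)(c+2)}\int_S\theta^2.
\end{equation}

Choose a homogeneous $\mathrm{SL}_c$-invariant $J$ of degree $k>0$ such that $J(f)$ is nonzero on every component of $S$. Then $J(f)$ is a section of $L^k\otimes(\det N)^{-k/2}$. This line bundle has first Chern class $k\gamma$, and hence degree zero. So $J(f)$ vanishes nowhere, and $\gamma=0$.

It follows that $z\mapsto[f_z]$ maps $S$ into an affine open subset of the GIT quotient, so it is constant on each component. The fiber over a stable point is a single orbit. Hence \emph{the forms $f_z$ on a component of $S$ are all projectively equivalent}. Their stabilizers are finite, so $\PP(N)$ becomes trivial on a finite \'etale cover of each component.

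\subsection{The case $d\geq2$}
By the last paragraph, $\ch_2(N)=c_1(N)^2/2c=2\theta^2/c$ numerically on $S$. Now \eqref{eq:RR} says that $(c+1)(c+2)=6c$. This means that $c\in\{1,2\}$, whereas $c\geq6$.

\subsection{The case $d=1$}
Here $g=2\mu+1$. By \eqref{eq:ch}, $\deg L_Z=2g$ and $\chi(L_Z)=0$, so $\chi(L_Z^2)=2g$. Every component of $Z$ generates $A$. If $Z$ were reducible, some component would have degree at most $g$. Then $(A,\Theta)$ would be a Jacobian by the Matsusaka--Ran criterion \cite{Ran}, and $\dim\Sing\Theta\geq g-4$. So $Z$ is integral.

Let $U\subseteq H^0(L_Z)$ be the span of the derivatives of $\vartheta$ of order $\mu$. Their values at $z$ are the coefficients of the pullback of $f_z$ along $V\to N_z$. This map has corank at most one, and $f_z$ is irreducible by \S\ref{sec:normal}. So $U$ has no base points. Its elements all have the same parity under $-1$, so $U\cdot U$ consists of even sections of $L_Z^2$.

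We claim that $\dim U\geq\mu+1$. Take general points $p_1,\dots,p_\mu\in Z$ and vectors $v_i\in T_{p_i}Z$. The section $\partial_{v_1}\cdots\partial_{v_\mu}\vartheta\in U$ vanishes at every $p_i$. If $\dim U\leq\mu$, it must be zero. The tangent lines of $Z$ span $V$, so this would give $U=0$.

\emph{Suppose that $b=0$.} Then $h^0(L_Z^2)=2g+1$. By Lemma \ref{lem:der}, the even part has dimension $g+1=2\mu+2$. Let $\Gamma\subseteq\PP^r$ be the image of $Z$ under $U$, so that $r\geq\mu$. Castelnuovo's estimate for a general hyperplane section \cite[Chapter III, \S2]{ACGH} gives
\[
2\mu+2\geq\dim U\cdot U\geq r+1+\min(\deg\Gamma,\,2r-1).
\]
Since $\mu\geq3$, it follows that $\mu\leq\deg\Gamma\leq\mu+1$. But $\deg\Gamma$ divides $\deg L_Z=4\mu+2$, and neither $\mu$ nor $\mu+1$ does.

\emph{Suppose that $b\neq0$.} The following argument imitates the description of singular points on Prym theta divisors in \cite{Mum}. By Proposition \ref{prop:FM}(2), all sections of $L_Z^2$ are even and $H^1(L_Z^2)=0$. The morphism defined by $U$ factors through $Z/\{\pm1\}$, so $L_Z$ is the pullback of a line bundle $M$ of degree $g$ on this quotient. Taking invariants gives $\chi(M^2)=2g$. Hence $\chi(M)=g$, and $h^0(L_Z)\geq g$.

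Let $p,q\in Z$ be general, and put $a=p+q$. By Proposition \ref{prop:FM}(2), every section of $L\otimes\sigma_a^*L$ on $Z$ extends to $A$. The extension is invariant under $\sigma_a$, so it vanishes at $p$ if and only if it vanishes at $q$. Thus $H^1(Z,L^2\otimes P_{-a}(-p-q))\neq0$. By Serre duality, $H^0(Z,P_{a-b}(p+q))\neq0$. Consequently
\[
h^0(E\otimes P_{a-b})\geq h^0(E)-2
\]
for every line bundle $E$ on $Z$. Note that $a-b=p-\sigma(q)$ is a general point of $Z-Z$.

Let $D_k$ be the sum of $k$ copies of $Z-Z$. For general $y\in D_{\mu-1}$, we get $h^0(L_Z\otimes P_y)\geq g-2(\mu-1)=3$. So $y\in Z^\vee$ by Proposition \ref{prop:FM}, and $Z+D_{\mu-1}\subseteq\Theta$. If $x\in Z+D_{\mu-2}$, the curves $x+Z-p$ with $p\in Z$ lie in $\Theta$ and pass through $x$, and their tangent lines there span $V$. So $x\in\Sing\Theta$. But $Z+D_{\mu-2}$ has dimension $2\mu-3=g-4$ by \S\ref{sec:nondeg}. This contradiction completes the proof of Theorem \ref{thm:main}. \qed

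\begin{proof}[Proof of Corollary \ref{cor:main}]
A component of $\Sing_m(\Theta)$ of dimension at least $\max(1,g-2m)$ lies in $Z$. This contradicts Theorem \ref{thm:main} if $A$ is Hodge general. It also does so if $A$ is simple and $g\geq4m-1$, since then $g-2m\geq(g-1)/2$.
\end{proof}

\subsection{A question}\label{sec:question}
Apart from simplicity, Hodge generality was used only in Lemma \ref{lem:scalar}. So Corollary \ref{cor:main} would hold for all simple $A$ and all $m$ if the following had a positive answer.

\begin{question}
In Set-up \ref{setup}, is the endomorphism $\varphi$ of \eqref{eq:phi} always a scalar?
\end{question}

\end{document}
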